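# On the Riemann zeta-function and the divisor problem: higher moments of $E^*(t)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E^*(t)=E(t)-2\pi\Delta^*(t/2\pi)$ be Jutila's difference between the error terms in the mean square of $|\zeta(\frac12+it)|$ and in the modified divisor problem. We prove that
$$\int_0^T|E^*(t)|^5dt\ll_\varepsilon T^{2-\frac1{136}+\varepsilon},\qquad \int_0^T|E^*(t)|^6dt\ll_\varepsilon T^{\frac94+\varepsilon},\qquad \int_0^T|E^*(t)|^{12}dt\ll_\varepsilon T^{4+\varepsilon},$$
and that $E^*(T)\ll_\varepsilon T^{11/36+\varepsilon}$.

## 1. Introduction and statement of results

With $\gamma_0$ denoting Euler's constant, write
$$\Delta(x)=\sum_{n\le x}d(n)-x(\log x+2\gamma_0-1),\qquad E(T)=\int_0^T|\zeta(\tfrac12+it)|^2dt-T\Big(\log\frac T{2\pi}+2\gamma_0-1\Big).$$
Following M. Jutila [16], put
$$\Delta^*(x)=-\Delta(x)+2\Delta(2x)-\tfrac12\Delta(4x),\qquad E^*(t)=E(t)-2\pi\Delta^*(t/2\pi),$$
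and let $M_k(T)=\int_0^T|E^*(t)|^kdt$. Jutila showed that $M_2(T)\ll T^{4/3}\log^3T$. A. Ivić [12], [13] obtained
$$M_3(T)\ll_\varepsilon T^{3/2+\varepsilon},\qquad M_5(T)\ll_\varepsilon T^{2+\varepsilon},\qquad M_{544/75}(T)\ll_\varepsilon T^{601/225+\varepsilon}.\tag{1.1}$$
Thus $M_k(T)\ll_\varepsilon T^{(k+3)/4+\varepsilon}$ for $3\le k\le5$. Our first result extends this range to $k=6$.

**THEOREM 1.** *We have*
$$M_6(T)\ll_\varepsilon T^{9/4+\varepsilon},\qquad M_{12}(T)\ll_\varepsilon T^{4+\varepsilon},\qquad E^*(T)\ll_\varepsilon T^{11/36+\varepsilon}.$$

Since $M_5\le M_3^{1/3}M_6^{2/3}$, the sixth and third moments together recover the fifth moment in (1.1). The exponent $11/36=0.3055\ldots$ may be compared with $131/416=0.3149\ldots$, obtained for $\Delta$ by Huxley [10] and for $E$ by Watt [19]. The fifth moment can itself be lowered.

**THEOREM 2.** *We have* $M_5(T)\ll_\varepsilon T^{2-1/136+\varepsilon}$.

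Hölder's inequality now gives

**Corollary 1.** For $3<k<6$ the exponent $(k+3)/4$ can be reduced. For $6\le k\le12$ we have $M_k(T)\ll_\varepsilon T^{1/2+7k/24+\varepsilon}$. In particular, $601/225=2.671\ldots$ in (1.1) may be replaced by $1177/450=2.615\ldots$.

By [12, Theorem 4], an exponent for $M_k$ is also an exponent for the $(2k+2)$-th moment of $|\zeta(\frac12+it)|$.

**Corollary 2.** We have
$$\int_0^T|\zeta(\tfrac12+it)|^{12}dt\ll_\varepsilon T^{2-1/136+\varepsilon},\qquad\int_0^T|\zeta(\tfrac12+it)|^{14}dt\ll_\varepsilon T^{9/4+\varepsilon}.$$

Heath-Brown's exponent $2$ for the twelfth moment [9] was first lowered, by $520/445121=0.00116\ldots$, in a recent preprint of de Faveri and Pandey [5]. Their large values theorem is used for Theorem 2, but not for Theorem 1.

Both theorems rest on a mean value estimate for the sums in the formulas of Voronoï ($\kappa=0$) and Atkinson ($\kappa=-\frac1{48}$). For smooth $\chi$ supported in $[1,2]$, put $e(x)=e^{2\pi ix}$ and
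$$\Phi_\kappa(t,n)=-\sqrt{2nt/\pi}+\kappa\sqrt{32\pi n^3/t},\qquad S_\kappa(t)=\sum_n(-1)^nd(n)\chi(n/N)e(\Phi_\kappa(t,n)),$$
$$G=\sqrt{T/N},\qquad F_\kappa(t)=T^{1/4}N^{-3/4}|S_\kappa(t)|,\qquad Z_G(t)=1+\int_{-\infty}^\infty\frac{|\zeta(\frac12+it+iGu)|^2}{1+u^2}du.$$

**THEOREM 3.** *If $T^{6/25}\ll G\ll T^{9/25}$, then*
$$\int_{T/2}^{3T}F_0(t)^{12}dt\ll_\varepsilon T^{3+\varepsilon}G^3(1+G^9T^{-3}).$$
*If moreover $G\le T^{1/3}$, then*
$$\int_{T/2}^{3T}F_{-1/48}(t)^{12}Z_G(t)^{-5}dt\ll_\varepsilon T^{3+\varepsilon}G^3.$$
*The implied constants depend on bounds for finitely many derivatives of $\chi$.*

As in the methods of Bombieri–Iwaniec [2] and Iwaniec–Mozzochi [15], short arcs of a hyperbola are brought to a standard form. Decoupling was introduced into that setting by Bourgain [3]. Here it is iterated on a space of lattices, so that no second spacing problem arises. The use of weights follows the refined decoupling of Guth, Iosevich, Ou and Wang [8]. The flow along a parabola on the space of affine lattices appears in Elkies–McMullen [6], and theta sums are treated as functions on this space by Marklof [17].

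One expects $M_k(T)\ll_\varepsilon T^{1+k/6+\varepsilon}$, which by [14] would be best possible for $k\ge2$. We do not reach this for any $k>3$.

## 2. The necessary lemmas

Fix a small $\delta>0$ and put $K=T^\delta$. Implied constants may depend on $\delta$. We write $A\lesssim B$ if $A\ll K^cB$ with an absolute constant $c$.

A *cutoff* is a smooth function from a family with a common compact support and uniformly bounded derivatives of each order. The $C^m$ norm is denoted by $\|\chi\|_m$. In one or two variables, a Fourier expansion gives $\chi=\sum_jc_j\chi_j$, where the $\chi_j$ are independent of $\chi$ and have a common compact support, $\|\chi_j\|_m\le1$, and $c_j\ll(1+|j|)^{-3}\|\chi\|_{m+3}$. Hence an $L^p$ bound for an expression linear in $\chi$ persists when $\chi$ depends on the variables of integration. We call this *separation*.

**LEMMA 1** (Robert–Sargos [18, Theorem 2]). *Fix a real $\alpha\ne0,1$. The number of integers $N<n_1,\dots,n_4\le2N$ with $|n_1^\alpha+n_2^\alpha-n_3^\alpha-n_4^\alpha|\le\eta N^\alpha$ is $\ll_\varepsilon N^\varepsilon(N^2+\eta N^4)$.*

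**LEMMA 2** (Bourgain–Demeter–Guth [4]; see also [7]). *Let $q\ge2$ and $p=q(q+1)$. For integers $i\ll K$, let $f_i\in L^p(\mathbb R^q)$ have Fourier support within $O(K^{-q})$ of the arc $\{(x,\dots,x^q):|Kx-i|\le1\}$. Then $\|\sum f_i\|_p\ll_\varepsilon K^\varepsilon(\sum\|f_i\|_p^2)^{1/2}$.*

By Hölder's inequality it follows that, for any positive numbers $s_i$,
$$\Big\|\sum f_i\Big\|_p^p\Big(\sum s_i\Big)^{1-p/2}\ll K^\delta\sum\|f_i\|_p^p\,s_i^{1-p/2}.\tag{2.1}$$

**LEMMA 3** (de Faveri–Pandey [5, Theorem 5.1 with $k=2$]). *Let $N\le W\le N^{4/3}$, $U\ge1$, $|a_n|\le1$ and $|\eta|\le cW/N^2$, where $c>0$ is small. Put $\Upsilon=1+|\eta|W$. Suppose that*
$$\Big|\sum_{N<n\le2N}a_ne\big(w((n/N)^{1/2}+\eta(n/N)^{3/2})\big)\Big|\ge U$$
*at $R$ points $w$ which are $1$-spaced and lie in an interval of length $W$. Let $R_2$ count the ordered pairs of these points, equal or not, at distance $O(\Upsilon)$. Then*
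$$R\ll_\varepsilon N^\varepsilon\big(N^2U^{-2}+N^{8/5}W^{3/5}U^{-12/5}R_2^{1/5}+N^{5/2}W^{3/2}\Upsilon^{1/4}U^{-5}\big).$$

**LEMMA 4.** *Let $\phi$ be a real Schwartz function with $\hat\phi(y)=\int\phi(u)e(-uy)du$ compactly supported. Let $T^{6/25}\ll H\le T^{1/3}$ and $t\in[T/2,3T]$. Then, with $\kappa=-\frac1{48}$,*
$$\int_{-K}^KE\big(t+uH\sqrt{t/T}\big)\phi(u)du=\Big(\frac{2t}\pi\Big)^{1/4}\Re\Big\{e^{\pi i/4}\sum_n\frac{(-1)^nd(n)}{n^{3/4}}\hat\phi\Big(H\sqrt{\frac n{2\pi T}}\Big)e(\Phi_\kappa(t,n))\Big\}+O(T^{1/5}).$$
*The same holds with $\kappa=0$ if $E(\cdot)$ is replaced by $2\pi\Delta^*(\cdot/2\pi)$.*

*Proof.* Insert Atkinson's formula ([1]; [12, Lemma 3]) or the Voronoï formula for $\Delta^*$ [11, (15.68)], with truncation parameter $T$. The length of Atkinson's second sum may be frozen with error $O(1)$. Integration by parts then removes that sum, and also the terms $n>KT/H^2$ of the main sum. In the remaining terms Taylor's formula gives a relative error $\lesssim n^{5/2}T^{-3/2}+n/T+H/T$. The total error is $\lesssim1+T^{3/2}H^{-11/2}\ll T^{9/50}$. ∎

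The count of diagonal pairs in the next lemma is the fourth power estimate that underlies [12].

**LEMMA 5.** *Let $T^{6/25}\ll G\le T^{1/3}$, and let $t_1,\dots,t_R\in[T/2,3T]$ be $G$-spaced with $F_\kappa(t_r)\ge V$. The number of pairs $(r,s)$ with $|t_r-t_s|\le N$ is $\lesssim TNV^{-4}$.*

*Proof.* We have $|S_\kappa(t_r)|^2\ll G^{-1}\int_{|t-t_r|\le G/2}(|S_\kappa|^2+|GS_\kappa'|^2)dt$, and $GS_\kappa'$ is a bounded combination of two sums of the same type. So it suffices to show, for any two such sums, that
$$\iint_{t\asymp T,\ |t-t'|\le2N}|S(t)\tilde S(t')|^2dt\,dt'\lesssim TN^3.\tag{2.2}$$

Insert smooth majorants and expand. Put $D=\sqrt{n_1}-\sqrt{n_2}$ and $D'=\sqrt{n_3}-\sqrt{n_4}$. Integration by parts in $t$ and in $t'$ leaves only $D,D'\ll K\sqrt T/N$. For these terms the part of the phase involving $\kappa$ is $O(K)$. Integration by parts with $t-t'$ fixed then leaves only $D-D'\ll K^2/\sqrt T$. If $\mathcal N$ counts the remaining quadruples, the integral in (2.2) is $\lesssim TN\mathcal N$.

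Let $B(x)=\sum\chi_0(n/N)e(x\sqrt n)$, where $\chi_0$ is a cutoff on $(0,\infty)$ majorizing $1_{[1,2]}$. The Fejér kernel gives
$$N\mathcal N\lesssim\int_{|x|\le\sqrt T}\int_{|y|\le N/\sqrt T}|B(x)B(x+y)|^2dy\,dx\ll\Big(\int_0^{4\sqrt N}|B|^2\Big)^2+\frac N{\sqrt T}\int_{\sqrt N}^{2\sqrt T}|B|^4.$$
The first term is $\lesssim N^3$, by termwise integration. For $x\asymp H\sqrt N$, where $1\le H\ll G\le N$, Poisson summation and stationary phase give
$$B(x)=(N/H)^{1/2}\sum_{h\asymp H}\chi_x(h/H)e(x^2/4h)+O(1)$$
with a cutoff $\chi_x$. Use separation, take $x^2$ as the variable, and apply Lemma 1 with $\alpha=-1$. This range contributes
$$\lesssim(N/H)^2H\sqrt N\,(H^2+H^3/N)\ll N^2\sqrt T$$
to $\int|B|^4$. Hence $\mathcal N\lesssim N^2$. ∎

## 3. The proof of Theorem 1

We use Theorem 3, which is proved independently in Section 5. Fix $\phi>0$ as in Lemma 4 with $\int\phi=1$. For $T^{6/25}\ll G\le T^{1/3}$ and both values of $\kappa$, we claim that
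$$\operatorname{meas}\{t\in[T/2,3T]:F_\kappa(t)\ge V\}\lesssim\min\Big(\frac{T^2}{GV^4},\ \frac{T^3G^3}{\min(V,G)^{12}}\Big).\tag{3.1}$$

The first bound follows from Lemma 5. For the second we must remove the weight $Z_G$. Put
$$I_H(t)=\int_{-K}^K\big|\zeta\big(\tfrac12+it+iuH\sqrt{t/T}\big)\big|^2\phi(u)du,\qquad I(t)=\max_{H=2^jG\le T^{1/3},\ j\ge0}I_H(t).$$
Since $E(t)\ll t^{1/3}$, we have $Z_{G'}(t)\ll\log T+I(t)$ for $G\ll G'\le T^{1/3}$. Integrate by parts, apply Lemma 4 to $\phi'$, and split the sum by a smooth partition of unity. Estimating the terms $n\ll T^{1/3}$ trivially, we find
$$I_H(t)\ll\log T+\sum_{G'}F_{-1/48}(t;G')/G',$$
where $G'$ runs over $O(\log T)$ values with $H\ll G'\le T^{1/3}$.

If $I(t)\ge\log^3T$, one of $O(\log^2T)$ fixed sums therefore satisfies $F_{-1/48}^{12}Z_{G'}^{-5}\gg G'^{12}$. By Theorem 3, such $t$ have measure $\lesssim T^3G^{-9}$. For all other $t$ we have $Z_G(t)\lesssim1$, and (3.1) follows from Theorem 3.

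Now suppose that $t\in[T,2T]$ and $|E^*(t)|\ge V\ge K^4T^{6/25}$. Put $H=V/K^3$. Since $|\zeta|^2\ge0$ and $d(n)\ll n^\varepsilon$,
$$E^*(t)\le E^*(t+u)+O((1+u)T^\varepsilon)\qquad(t\asymp T,\ 0\le u\le T).$$
So the average of $E^*$ in Lemma 4 has modulus at least $V/2$ at one of the points $t\pm2HK$. The terms $n\ll T^{7/25}$ contribute $O(T^{6/25}\log T)$ to the difference of the two series. Hence, at that point, one of $O(\log T)$ functions of the following two kinds is $\gg V/\log T$:

(i) $F_\kappa$, with $H\ll G\le T^{1/3}$;

(ii) $F^*=T^{1/4}N^{-3/4}|S_{-1/48}-S_0|$, with $T^{1/3}<G\ll T^{9/25}$.

In case (ii) we have $F^*=TG^{-3}F_0$, with a cutoff depending on $t$. Lemma 1 with $\alpha=\frac12$ gives $\int F_0^4\lesssim TG^2$. By separation and Theorem 3,
$$\int F^{*4}dt\lesssim T^5G^{-10}\le T^{5/3},\qquad\int F^{*12}dt\lesssim T^{12}G^{-24}\le T^4.\tag{3.2}$$
Thus $F^*$ satisfies (3.1) with $T^{1/3}$ in place of $G$. Taking the geometric mean of the two bounds in (3.1), with weights $\frac34$ and $\frac14$, eliminates $G$. We conclude that
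$$\operatorname{meas}\{t\in[T,2T]:|E^*(t)|\ge V\}\lesssim\min\big(T^{9/4}V^{-6},\,T^4V^{-12}\big).\tag{3.3}$$

By the third moment in (1.1), the values $|E^*|\le K^4T^{6/25}$ contribute
$$\lesssim T^{3/2+6(k-3)/25}\tag{3.4}$$
to $M_k(2T)$. Summing over dyadic $V$ and $T$ gives both moment bounds.

For the pointwise bound suppose that $V\ge K^3T^{11/36}$, so that $G\gg T^{11/36}$. Moving $t$ by at most $G$ only changes the cutoff in $S_\kappa(t)$. By separation it is enough to bound averages of our functions over intervals of length $G$. In case (ii), (3.2) gives $\lesssim(T^4/G)^{1/12}\le T^{11/36}$. In case (i), (3.1) and the trivial bound $F_\kappa\lesssim(T/G)^{1/2}$ give
$$\lesssim(T^3G^2)^{1/12}+(T/G)^{1/2}T^3G^{-10}\ll T^{11/36}.$$
This completes the proof.

## 4. The proof of Theorem 2

We must bound $V^5\operatorname{meas}\{t\in[T,2T]:|E^*(t)|\ge V\}$ by $\lesssim T^{271/136}$. By (3.3) and (3.4) we may assume that $K^4T^{6/25}\le V\le T^{35/136}$. The first bound in (3.1) then settles case (ii), and also case (i) when $G\ge T^{9/34}$.

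It remains to show that $RGV^5\lesssim T^{271/136}$ for any $R$ points which are $G$-spaced and satisfy $F_\kappa\gg V/\log T$, where
$$T^{6/25}\ll G\le T^{9/34},\qquad V\lesssim G.$$

Put $w=(2Nt/\pi)^{1/2}\asymp T/G$, so that the points are $\gg1$ apart in $w$. We have
$$-\Phi_\kappa(t,n)=w(n/N)^{1/2}-8\kappa N^2w^{-1}(n/N)^{3/2}.$$
Divide the range of $w$ into $J\ll T/(GW)$ intervals $[w_0,w_0+W]$, where $W=T^{21/34}$, and write
$$\frac1w=\frac2{w_0}-\frac w{w_0^2}+\frac{(w-w_0)^2}{ww_0^2}.$$
The first term is absorbed in the coefficients. The last contributes $O(T^{4/17}/G)=O(T^{-1/300})$ to the phase, and is removed by a Taylor expansion with a bounded number of terms.

We are left with sums as in Lemma 3, with
$$\eta\ll G^{-2},\qquad\Upsilon\ll W/G^2,\qquad U\gtrsim VT^{1/2}G^{-3/2}.$$
The hypotheses of that lemma hold because $T^{8/17}\le N\ll T^{13/25}$. Since $G\Upsilon=o(N)$, Lemma 5 bounds the sum of $R_2$ over all the intervals by $\lesssim TNV^{-4}$. Hence $\sum R_2^{1/5}\lesssim J^{4/5}(TNV^{-4})^{1/5}$, and
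$$RGV^5\lesssim\frac{T^2V^3}{GW}+\Big(\frac{T^8GV^9}W\Big)^{1/5}+TW^{3/4}G^2.$$
The first term is $\lesssim T^{19/10}$. The other two increase with $G$ and $V$, and both equal $T^{271/136}$ at $G=T^{9/34}$, $V=T^{35/136}$. This proves Theorem 2.

## 5. The proof of Theorem 3

### 5.1. Lattices

Let $\mathcal X$ be the space of pairs $\xi=(\Lambda,\psi)$, where $\Lambda\subset\mathbb R^2$ is a lattice of covolume one and $\psi$ is a function on $\Lambda$ with
$$|\psi|=1,\qquad\psi(v+v')=(-1)^{\det(v,v')}\psi(v)\psi(v').$$
An example is $\xi_0=(\mathbb Z^2,(-1)^{ab})$. Two choices of $\psi$ differ by a character. We give $\mathcal X$ the probability measure which is Haar measure in $\Lambda$ and uniform in $\psi$, and put $\xi(f)=\sum_{v\in\Lambda}\psi(v)f(v)$.

The operators
$$(gf)(v)=e(z\cdot v)f(Lv),\qquad z\in\mathbb R^2,\quad L=\begin{pmatrix}\alpha&\beta\\\gamma&\alpha'\end{pmatrix}\in SL_2(\mathbb R),$$
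form a group. The rule $(\xi g)(f)=\xi(gf)$ defines a transitive, measure-preserving action on $\mathcal X$. Set
$$|g|_\ell=\max\big(|\alpha-1|,\,|\alpha'-1|,\,\ell|\beta|,\,|\gamma|/\ell,\,|z_1|/\ell^2,\,|z_2|/\ell\big).$$
Conjugation by $f(v)\mapsto f(\ell^2v_1,\ell v_2)$ turns $|\cdot|_\ell$ into $|\cdot|_1$; we call this rescaling. Hence, among elements of bounded size, $|gg'|_\ell\ll|g|_\ell+|g'|_\ell$ and $|g^{-1}|_\ell\ll|g|_\ell$. Also
$$|g|_k\le(\ell/k)^2|g|_\ell\qquad(k\le\ell).\tag{5.1}$$

Let $u^\nu_\sigma$ ($\sigma\in\mathbb R$) be the one-parameter group with
$$L=\begin{pmatrix}\cosh\nu\sigma&-\nu\sinh\nu\sigma\\-\nu^{-1}\sinh\nu\sigma&\cosh\nu\sigma\end{pmatrix},\qquad z=\Big(\frac{2(1-\cosh\nu\sigma)}{\nu^2},\frac{2\sinh\nu\sigma}\nu\Big).$$
It is analytic in $\nu^2$ and rescales to $u^{\nu\ell}_{\sigma/\ell}$. So if $\nu\ell$, $\nu'\ell$, $\sigma/\ell$ and $|g|_\ell$ are bounded, then
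$$|u^\nu_{-\sigma}\,g\,u^{\nu'}_\sigma|_\ell\ll|g|_\ell+\ell^2|\nu^2-\nu'^2|.\tag{5.2}$$

Let $Y(\xi)$ be the set of $\mathbf y\in\mathbb R^2$ such that $\psi(v)e(\mathbf y\cdot v)=\pm1$ on $\Lambda$. It is a translate of half the dual lattice. Since $2(-1)^{ab}=1+(-1)^a+(-1)^b-(-1)^{a+b}$, Poisson summation gives
$$|\xi(f)|\le\sum_{\mathbf y\in Y(\xi)}|\hat f(\mathbf y)|.\tag{5.3}$$
Put $Q_k(\xi)=\sum_{\mathbf y\in Y(\xi)}(1+|y_1|/k^2+|y_2|/k)^{-10}$. Then
$$Q_k(\xi g)\asymp Q_k(\xi)\quad\text{if }|g|_k\ll1,\qquad\int_{\mathcal X}Q_k^2\ll k^3+k^6.\tag{5.4}$$
The first relation follows from $L^{\mathsf T}Y(\xi g)=Y(\xi)-z$. For the second, average over the translate and apply Siegel's mean value theorem.

### 5.2. Induction on scales

Let $q\in\{3,4\}$ and $p=q(q+1)$. Suppose we are given a measure space $\Omega$ with increasing subsets $\Omega_C$, a flow $\omega\mapsto\omega_\sigma$, an increasing family of positive functions $w_C$, and distributions $\mathcal F_\ell(\omega,\cdot)$ acting on cutoffs $\chi(x,y)$. Put
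$$\mathcal S_{\ell,C}(\omega)=\int_{|\sigma|\le C\ell}w_C(\omega_\sigma)d\sigma,\qquad e_P(x,y)=e\big((1+K^{-q}y)P(x)\big).$$
We say that *the bound $B$ holds at scale $\ell$* if for every $C$ there are $C'$ and $m$, independent of $T$, such that
$$\int_{\Omega_C}|\mathcal F_\ell(\omega,\chi)|^p\,\mathcal S_{\ell,C'}(\omega)^{1-p/2}d\omega\ll B\|\chi\|_m^p\qquad(\operatorname{supp}\chi\subset[-C,C]^2).\tag{5.5}$$
Call a map *admissible* if it and its inverse send each $\Omega_C$ into some $\Omega_{C'}$ with bounded distortion of measure. Consider the following conditions.

**(A)** For $\sigma\ll\ell$ the map $\omega\mapsto\omega_\sigma$ is admissible, and
$$|\mathcal F_\ell(\omega,\chi(K(x-\sigma/\ell),y))|=|\mathcal F_{\ell/K}(\omega_\sigma,\chi)|.$$

**(B)** For each real polynomial $P$ of degree $\le q$ with coefficients $O(K^{q+1})$, there is an admissible map $\omega\mapsto\omega'$ such that
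$$w_C(\omega'_\sigma)\le w_{C'}(\omega_\sigma),\qquad w_C(\omega_\sigma)\le w_{C'}(\omega'_\sigma)\qquad(\sigma\ll\ell)$$
with a suitable $C'$, and
$$|\mathcal F_\ell(\omega',\chi)|=|\mathcal F_\ell(\omega,\chi_1e_P)|,\qquad|\mathcal F_\ell(\omega,\chi e_P)|=|\mathcal F_\ell(\omega',\chi_2)|.$$
The cutoffs $\chi_1,\chi_2$ may depend on $\omega$ and $P$, and each of their norms is bounded by some norm of $\chi$. Error terms whose contribution to (5.5) is $O(B\|\chi\|_m^p)$ are allowed.

**LEMMA 6.** *Assume (A) at scale $\ell$, and (B) at scales $\ell$ and $\ell/K$. If the bound $B$ holds at scale $\ell/K$, then the bound $K^{1+\delta}B$ holds at scale $\ell$.*

*Proof.* Let $|P|$ be the largest coefficient of $P$ in modulus. By (B) and separation, (5.5) at scale $\ell/K$ remains true, with some $C'=C_1$, when $\chi$ is replaced on the left by $\chi e_P$ and $|P|\ll K^{q+1}$. For arbitrary $P$ it holds with an extra factor $(1+|P|)^{mp}$, on regarding $e_P$ as part of $\chi$.

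Put $s_i(\omega)=\mathcal S_{\ell/K,C_1}(\omega_{i\ell/K})$ for $i\ll K$. Let $P(x)=p_1x+\dots+p_qx^q$ with $|P|\le K^q$, and substitute $\omega'$ for $\omega$ in (5.5) at scale $\ell$. If $C'$ is large, then $\mathcal S_{\ell,C'}(\omega')\gg\sum_is_i(\omega)$. Use (B), average over $P$, and apply separation. It remains to bound
$$K^{-q^2}\int_{|P|\le K^q}\int_{\Omega_{C_2}}|\mathcal F_\ell(\omega,\chi e_P)|^p\Big(\sum_is_i(\omega)\Big)^{1-p/2}d\omega\,dP$$
for a fixed cutoff $\chi$.

Write $\chi=\sum_i\chi^{(i)}$ by a smooth partition of unity, with $\chi^{(i)}$ supported in $|Kx-i|\le1$. Let $\phi_1$ be a Schwartz function on $\mathbb R^q$ with compact Fourier support and $|\phi_1|\ge1$ on $[-1,1]^q$. For each $\omega$ apply (2.1) to
$$f_i(P)=\phi_1(K^{-q}P)\,\mathcal F_\ell(\omega,\chi^{(i)}e_P).$$
By (A), the $i$-th resulting integral over $\omega$ is of the kind bounded in the first paragraph, with the polynomial $P((x+i)/K)$. For $|P|>K^{q+1}$, the decay of $\phi_1$ absorbs the factor $(1+|P|)^{mp}$. So each of the $O(K)$ terms contributes $O(K^\delta B\|\chi\|_m^p)$. ∎

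We shall use $O(1/\delta)$ steps, so the factors $K^\delta$ accumulate to $K^{O(1)}$.

### 5.3. Theta sums

For Schwartz functions on $\mathbb R$, define
$$\mathcal A(h_1,h_2)(v)=\int h_1(x+\tfrac12v_1)\overline{h_2(x-\tfrac12v_1)}\,e(v_2x)dx.$$
Poisson summation gives $\xi_0(\mathcal A(h_1,h_2))=\sum_nh_1(n)\overline{\sum_nh_2(n)}$. Consider the five operations
$$h\mapsto e(z_1x)h(x),\quad h(x-z_2),\quad e(\tfrac12\gamma x^2)h(x),\quad\alpha^{1/2}h(\alpha x),\quad|\beta|^{-1/2}\!\int e\Big(\frac{(x-y)^2}{2\beta}\Big)h(y)dy.$$
Applied to both $h_1$ and $h_2$, they turn $\mathcal A$ into
$$e(z_1v_1)\mathcal A,\quad e(z_2v_2)\mathcal A,\quad\mathcal A(v_1,v_2+\gamma v_1),\quad\mathcal A(\alpha v_1,v_2/\alpha),\quad\mathcal A(v_1+\beta v_2,v_2).$$
These maps generate our group, so each $g$ is induced by an operator $U_g$. For $\xi=\xi_0g$ put $\Theta_\xi(h)=\sum_n(U_gh)(n)$. This is defined up to a constant of modulus one, and by (5.3)
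$$\xi(\mathcal A(h_1,h_2))=\Theta_\xi(h_1)\overline{\Theta_\xi(h_2)},\qquad|\Theta_\xi(h)|^2\ll Q_1(\xi)\|h\|_*^2,\tag{5.6}$$
where $\|\cdot\|_*$ is a fixed Schwartz norm.

Put $h_{\ell,\chi}(x)=\chi(x/2\ell)e(-x^3/12)$. Up to a constant of modulus one, the operator attached to $u^0_\sigma$ replaces $\chi$ by $\chi(\cdot-\sigma/\ell)$.

**LEMMA 7.** *Let $\ell\ge1$, $|g|_\ell\ll\eta\ll K^{-1}$ and $\ell^3\eta^2\ll1$. Let $P_0$ be a real quartic which is $O(\eta\ell^3)$ on $[-\ell,\ell]$. Then*
$$U_g\big(e(P_0)h_{\ell,\chi}\big)=e(P_0+P_g)h_{\ell,\chi_1}+h_0,$$
*where $\chi_1$ is a cutoff, $\|h_0\|_*\ll1$, and*
$$P_g(x)=z_1x+(\tfrac12\gamma+\tfrac14z_2)x^2-\tfrac14(\alpha-1)x^3-\tfrac1{32}\beta x^4.$$

*Proof.* Factor $U_g$ into the five operations, with the fifth acting last. Terms of second order in $\eta$ contribute $O(\ell^3\eta^2)$ to the phase and are absorbed in $\chi_1$. For the first four operations the claim is Taylor's formula.

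For the fifth, when $x\ll\ell$, apply stationary phase with the large parameter $\ell^2/|\beta|$. The critical point is uniformly nondegenerate because $\beta\ell\ll\eta$. A phase $\varphi$ becomes $\varphi-\frac12\beta\varphi'^2+O(\beta^2\ell^5)$, which produces the term $-\beta x^4/32$. At distance at least $\ell$ from the support there is no critical point. Each integration by parts then saves a factor $\gg\ell(\ell+|x|)/|\beta|$, and this part is $h_0$. ∎

For $K\le k\le T$ and sufficiently large constants $C_0,m_0$, put
$$\theta(\xi)=k^{-1/2}\sup\{|\Theta_\xi(h_{k,\chi})|:\operatorname{supp}\chi\subset[-1,1],\ \|\chi\|_{m_0}\le1\},$$
$$\mathcal Q(\xi)=1+\frac1k\int_{|\sigma|\le C_0k}Q_1(\xi u^0_\sigma)d\sigma.$$

**LEMMA 8.** *We have $\theta^2\ll k\mathcal Q$, $\ \int_{\mathcal X}\mathcal Q^2\ll1$ and $\int_{\mathcal X}\theta^{20}\mathcal Q^{-8}\lesssim1$.*

*Proof.* For the first bound cut $h_{k,\chi}$ into pieces of unit length, and use (5.6) and the Cauchy–Schwarz inequality. The second follows from (5.4).

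For the third take $q=4$, $\Omega_C=\mathcal X$, $\xi_\sigma=\xi u^0_\sigma$ and
$$\mathcal F_\ell(\xi,\chi)=\Theta_\xi(h_{\ell,\chi(\cdot,0)}),\qquad w_C(\xi)=\sup_{|g|_1\le C}Q_1(\xi g)^{8/9}.$$
Condition (A) was noted above. By (5.4), a term $O(Q_1^{1/2})$ contributes $O(\int Q_1^2)=O(1)$ to (5.5) when $\ell\ge1$. In particular, by (5.6), a bound $B\lesssim1$ holds for $1\le\ell\le K^6$.

For $\ell\ge K^5$ choose $g$ with $P_g(x)=P(x/2\ell)-P(0)$ and $|g|_\ell\ll K^5\ell^{-3}$, and put $\xi'=\xi g$. Lemma 7, applied to $g$ and $g^{-1}$, gives the identities in (B). The comparison of weights follows from (5.1) and (5.2). By Lemma 6, a bound $B\lesssim k$ holds at scale $k$. Jensen's inequality gives $\mathcal S_{k,C'}^9\ll k^9\mathcal Q^8$, and separation handles the supremum in $\theta$. ∎

### 5.4. The sums attached to a hyperbola

Fix $\rho\asymp T^{1/3}/G$ and $1\le\mu_0\ll\sqrt N$. Note that $T^{-2/75}\ll\rho\ll T^{7/75}$. We distinguish two cases.

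*Case I:* $\kappa=0$ or $\rho\le K^5$. Put $k=\ell_0=K^{10}\rho^{-1/2}$ and $w=\rho^{3/2}Q_k^2$.

*Case II:* $\kappa=-\frac1{48}$ and $\rho>K^5$. Put $k=K^{-4}\rho$, $\ell_0=K^2\rho$ and $w=\theta^2+\mathcal Q^2\min(\mathcal Q,k)$.

In both cases take $q=3$, use the scales $\ell=K^j\ell_0\le K^{-4}T^{1/3}$ with $j\ge0$, and put
$$w_C(\xi)=\sup\{w(\xi g):|g|_k\le CK^4/(\rho k^2)\}.$$
All these scales satisfy $\rho\ell^2\ge K^{19}$, and also $\ell\ge K^2\rho$ if $\kappa\ne0$.

For $0\le\nu\ll T^{-1/3}$ introduce coordinates $(r,s)$ and a phase by
$$v=r(\cosh\nu s,\ \nu^{-1}\sinh\nu s),\qquad\varphi_\nu(v)=2\nu^{-2}(v_1-r)+\kappa r^3.$$
For $\nu=0$ this means $v=(r,rs)$ and $\varphi_0=rs^2+\kappa r^3$. Put
$$\mathcal F_\ell(\xi,\nu;\chi)=\xi(f),\qquad f(v)=\chi\big(s/\ell,\ K^3(r/\rho-1)\big)e(\varphi_\nu(v)).\tag{5.7}$$
The operator $u^\nu_\sigma$ preserves $e(\varphi_\nu)$ and replaces $s$ by $s-\sigma$ in the cutoff. This gives the identity in (A).

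We use two spaces. The first is $\mathcal X$ itself, with $\nu=0$. The second, $\Omega$, consists of the pairs $\omega=(\xi,v^0)$ with $v^0\in\Lambda$ primitive. It carries the invariant measure $\int_{\mathcal X}\sum_{v^0}$, and we set $\nu=v^0_1/v^0_2$.

Where $v_1^0,v_2^0>0$, the space $\Omega$ has coordinates $t,\mu>0$, $\tau\in[0,1)$, $\mathbf c\in[0,1)^2$, as follows. Put $\nu=(4\pi/t)^{1/3}$. The vector $v\in\Lambda$ corresponding to $(a,b)\in\mathbb Z^2$, and the value $\psi(v)$, are given by
$$v_1-\nu v_2=\sqrt{2\nu}\,\mu a,\qquad v_1+\nu v_2=\sqrt{2\nu}\,\frac{b+\tau a}\mu,\qquad\psi(v)=(-1)^{ab}e(c_1a+c_2b-2\nu^{-2}v_1),\tag{5.8}$$
and $v^0$ corresponds to $(0,1)$. Up to constant factors the measure is
$$dv^0\,d\tau\,d\mathbf c=\mu^{-3}t^{-1}\,dt\,d\mu\,d\tau\,d\mathbf c.\tag{5.9}$$
Let $\Omega_C$ be the set where $t/T$ and $\mu/\mu_0$ lie in $[1/C,C]$. The flow $u^\nu_\sigma$ only multiplies $\mu$ by $e^{\nu\sigma}$, so it is admissible.

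To verify (B), let $P=p_0+\dots+p_3x^3$ and choose $g$ with
$$\gamma=0,\qquad z_1=\frac{p_0}\rho,\qquad z_2=\frac{p_1}{\rho\ell},\qquad\alpha=1-\frac{p_2}{3\rho\ell^2},\qquad\beta=-\frac{p_3}{\rho\ell^3}.$$
Then $|g|_\ell\ll\eta:=K^4/(\rho\ell^2)$. On $\mathcal X$ take $\xi'=\xi g$ and $\nu'=0$. On $\Omega$ take $\omega'=(\xi g,Lv^0)$, so that $\nu'=\alpha(\alpha\nu+\beta)$ and $\ell(\nu'-\nu)\ll\eta$. This map is admissible for $\ell\ge\ell_1/K$, where $\ell_1=T^{1/6}\rho^{-1/4}$, because then $\beta=o(T^{-1/3})$. The comparison of weights follows from (5.1) and (5.2).

Let $(r',s')$ be the $\nu'$-coordinates of $Lv$, and let $\Psi=z\cdot v+\varphi_{\nu'}(Lv)-\varphi_\nu(v)$. Consider $r'/r-1$, $(s'-s)/\ell$ and, for $\kappa=0$, $\Psi/(r\ell^2)$. These are analytic functions of $x=s/\ell$, $\nu\ell$, $(\nu'-\nu)\ell$ and the rescaled entries of $g$. They vanish when $g=1$ and $\nu'=\nu$, so they are $O(\eta)$. At $\nu=0$ the linear part of the last one is $P(x)/(\rho\ell^2)$, since $\varphi_0=v_2^2/v_1$ and $\varphi_{\nu'}$ is even in $\nu'$. For either $\kappa$ we get
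$$\Psi=(r/\rho)P(x)+O\big(\rho\ell^2\eta(\eta+\nu\ell)+|\kappa|\rho^3\eta\big).$$
The error is $O(1)$, together with all its derivatives in the variables of the cutoff. Those variables themselves change by $O(K^3\eta)=o(1)$. This proves (B).

### 5.5. The smallest scale

We claim that on $\mathcal X$ a bound
$$B\lesssim\rho^{12}\ell\,(1+\rho^{-3/2})\tag{5.10}$$
holds at scale $\ell=\ell_0$. Let $f$ be as in (5.7), with $\nu=0$.

In Case I, $f$ is supported where $v_1\asymp\rho$ and $v_2\ll\rho k$, and $\partial_1^i\partial_2^jf\lesssim\rho^{-i}(\rho k)^{-j}$ for $i+j\le10$. By (5.3), $|\xi(f)|\lesssim\rho^2kQ_k$. Also $\mathcal S_{\ell_0,1}\gg k\rho^{3/2}Q_k^2$. Now (5.4) gives (5.10).

In Case II write $f(v)=\int\mathcal K(x+\frac12v_1,x-\frac12v_1)e(v_2x)dx$. With $x_{1,2}=x\pm\frac12r$, Fourier inversion and the value $\kappa=-\frac1{48}$ give
$$\mathcal K(x_1,x_2)=e\Big(\frac{x_2^3-x_1^3}{12}\Big)\,r\int\chi\big(s/\ell_0,K^3(r/\rho-1)\big)\,e\big(r(s-\tfrac12x)^2\big)ds.$$
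The integral is $r^{-1/2}$ times a function of $x/\ell_0$ and $K^3(r/\rho-1)$ with bounded derivatives. Outside a range $x\ll\ell_0$ it is negligible and rapidly decreasing, and that part contributes $O(Q_1(\xi))$ to $\xi(f)$.

On the rest, insert continuous partitions of unity at scale $k$ in $x_1$ and $x_2$, and separate these variables by Fourier series. By (5.6),
$$|\xi(f)|\ll\frac{\rho^{1/2}}k\Big(\int_{|\sigma|\le C'\ell_0}\theta(\xi u^0_\sigma)d\sigma\Big)^2+Q_1(\xi)\lesssim\rho^{1/2}\int_{|\sigma|\le C'\ell_0}(\theta^2+\mathcal Q)(\xi u^0_\sigma)d\sigma.$$
By Hölder's inequality, (5.10) follows if $\int_{\mathcal X}(\theta^2+\mathcal Q)^{12}w^{-5}\lesssim1$. We have $\mathcal Q^{12}w^{-5}\le\mathcal Q^2$. If $\mathcal Q\le k$, then $w^5\ge\theta^4\mathcal Q^9$. If $\mathcal Q>k$, then $w^5\ge k^5\mathcal Q^{10}\gg\theta^4\mathcal Q^8$. So $\theta^{24}w^{-5}\ll\theta^{20}\mathcal Q^{-8}$ throughout, and Lemma 8 proves the claim.

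By Lemma 6, (5.10) holds on $\mathcal X$ at the largest scale $\ell\le\ell_1$. At this scale $(\nu\ell)^2\ll1/(\rho\ell^2)$ on $\Omega_C$. Replacing $\nu$ by $0$ therefore only changes the cutoff in (5.7) and, by (5.2), the constant in $w_C$. For $\omega\in\Omega_C$ the vector $v^0$ lies in a fixed rectangle centred at $0$ of area $O(\mu_0^{-2})$. Such a rectangle contains $O(1)$ primitive vectors of any $\Lambda$. By separation, (5.10) holds on $\Omega$ at this scale. Lemma 6 then gives it on $\Omega$ at all larger scales.

### 5.6. The weight along the hyperbola

Let $\xi_{t,\mu}$ be given by (5.8) with $\tau=0$ and $\mathbf c=0$.

**LEMMA 9.** *For $t\in[T/2,3T]$, the integral $\int_{\mu_0/2}^{2\mu_0}w_C(\xi_{t,\mu})\,d\mu/\mu$ is $\lesssim1+\rho^{-3/2}$ in Case I, and $\lesssim Z_G(t)$ in Case II.*

*Proof.* Put $X=\sqrt{2t/\pi}$ and $M=X/(2\mu)$. The points of $Y(\xi_{t,\mu})$ correspond to the integer pairs
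$$m_{1,2}=X\mu^{\pm1}\big(1-\tfrac12\nu^2y_1\pm\tfrac12\nu y_2\big).$$
If $|y_1|\le\lambda^2$, $|y_2|\le\lambda$ and $\nu\lambda\le\frac12$, then
$$m_1m_2=X^2+O(\lambda^2/\nu),\qquad\log(m_2/2M)\ll\nu\lambda.\tag{5.11}$$
Larger boxes contain $O(T(\nu\lambda)^4)$ points, and their contribution below is negligible. Let $j=k$ in Case I and $j=1$ in Case II. Summing over dyadic $\lambda\ge j$ and using $d(n)\ll n^\varepsilon$, we obtain
$$\int Q_j(\xi_{t,\mu})\,d\mu/\mu\lesssim j^3.\tag{5.12}$$

Write $\mu=e^{\nu\sigma}$ and $\sqrt{b/a}=e^{\nu\sigma_{a,b}}$. With the maximum taken over coprime $a,b\ge1$ such that $ab\le T$, put
$$D_\lambda=\max\frac{(\nu ab)^{-1/2}}{\lambda+|\sigma-\sigma_{a,b}|},\qquad\text{so that}\qquad\int D_\lambda^2\frac{d\mu}\mu\ll\frac1\lambda\sum\frac1{ab}\lesssim\frac1\lambda.\tag{5.13}$$
A lattice vector with $a,b>0$ has $r=\sqrt{2\nu ab}$ and $s=\sigma_{a,b}-\sigma$. A nonzero one with $ab\le0$ has $|v_2|\gg\nu^{-1/2}/\mu$. A translate of a plane lattice with covolume $A$ and shortest vector of length $l$ has $O(1+1/l+1/A)$ points in a unit disc. Since the dual of $\Lambda$ is $\Lambda$ turned through a right angle, this gives
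$$Q_j(\xi_{t,\mu})\ll1+j^3+j^2\nu^{1/2}\mu+j^2D_j.\tag{5.14}$$
Note that $\nu^{1/2}\mu\asymp(\nu M)^{-1}\ll\rho$.

In Case I it follows that $Q_k^2\lesssim(1+k^3)Q_k+k^4D_k^2$. The claim then follows from (5.4), (5.12) and (5.13).

In Case II the supremum defining $w_C$ is over $|g|_k\ll k^{-3}$, and $\nu^2k^5\le1$. By (5.1), (5.2) and (5.4), $\mathcal Q(\xi_{t,\mu}g)$ is bounded by a multiple of $1$ plus the average of $Q_1$ over a $\sigma$-interval of length $2C_0k$ along the hyperbola. We show that
$$\mathcal Q(\xi_{t,\mu}g)\lesssim1+D_k.\tag{5.15}$$

Suppose first that $\nu M\le1$. For $\lambda\ge1$, the number of pairs satisfying (5.11) somewhere on the interval is
$$\ll\big(1+\nu M(k+\lambda)\big)\big(1+\lambda^2/(\nu M)\big)\lesssim\lambda^3k.$$
Each pair does so on a $\sigma$-set of measure $O(\lambda)$. Hence $\mathcal Q\lesssim1$.

Suppose next that $\nu M>1$, so that $Q_1\ll1+D_1$ by (5.14). Consider the pairs with $(\nu ab)^{-1/2}\asymp h\ge1$. Their points $\sigma_{a,b}$ are $\gg h^2$ apart, because $|ab'-a'b|\ge1$. At each $\sigma$ only the nearest point matters, so $O(1+k/h^2)$ pairs are relevant on the interval. Each contributes $\lesssim h/(k+|\sigma-\sigma_{a,b}|)$ to the average. Summing over dyadic $h$ proves (5.15).

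Consequently $\mathcal Q^2\min(\mathcal Q,k)\lesssim1+kD_k^2$, whose integral is $\lesssim1$ by (5.13).

It remains to treat $\theta^2$. Write $\xi_{t,\mu}=\xi'g_\nu$, where $(g_\nu f)(v)=f(v_1+\nu v_2,v_2)$. By (5.8), $\xi'$ arises from $\xi_0$ through the first four operations of §5.3, and
$$|\Theta_{\xi'}(h)|=\Big(\frac2{\nu M}\Big)^{1/2}\Big|\sum_ne\Big(\frac{tn}{2\pi M}-\frac{x_n^2}{4\nu}\Big)h(x_n)\Big|,\qquad x_n=\frac2\nu\Big(1-\frac nM\Big).$$
Apply Lemma 7 to $g_\nu g$ at scale $k$. Here $P_{g_\nu g}=-\nu x^4/32+O(1)$, and for $x_n\ll k$
$$\frac{tn}{2\pi M}-\frac{x_n^2}{4\nu}-\frac{x_n^3}{12}-\frac{\nu x_n^4}{32}=\frac t{2\pi}\Big(1+\log\frac nM\Big)+O(\nu^2k^5).$$
With $H=1/(\nu k)\asymp K^4G$, we obtain
$$\theta(\xi_{t,\mu}g)^2\ll Q_1(\xi_{t,\mu})+H\sup_\chi\Big|\sum_n\chi\Big(H\log\frac nM\Big)n^{-1/2+it}\Big|^2,$$
where $\chi$ has bounded support and $\|\chi\|_{10}\le1$. By Mellin inversion the last sum equals
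$$\int\hat\chi(u)M^{-2\pi iHu}\zeta(\tfrac12-it-2\pi iHu)du+O(T^{-1}).$$
Separation, Plancherel's theorem in $\log M$ and (5.12) show that $\theta^2$ contributes $\lesssim Z_{2\pi H}(t)\lesssim Z_G(t)$. ∎

### 5.7. Completion of the proof

Let $\ell$ be the largest scale, so that $K^{-5}T^{1/3}<\ell\le K^{-4}T^{1/3}$. For the lattice $\xi_{t,\mu}$ and $a,b\ge1$, (5.8) gives
$$r=\sqrt{2\nu ab},\qquad e^{\nu s}=\mu^{-1}\sqrt{b/a},\qquad\psi(v)e(\varphi_\nu(v))=(-1)^{ab}e(\Phi_\kappa(t,ab)).$$
Write $n=ab$ in $S_\kappa(t)$. Smooth partitions of unity split the sum into $K^{O(1)}$ pieces $S(t)$, on each of which
$$r=\rho(1+O(K^{-3})),\qquad\sqrt{b/a}=\mu_0(1+O(\ell T^{-1/3})).$$
By symmetry in $a$ and $b$ we may assume that $1\le\mu_0\ll\sqrt N$. With a small constant $c>0$, restrict $\omega$ to the region
$$\Big|\log\frac\mu{\mu_0}\Big|\le\frac\ell{T^{1/3}},\qquad\tau\le\frac{c\mu_0^2}{\sqrt{NT}},\qquad c_1\le\frac{c\mu_0}{\sqrt N},\qquad c_2\le\frac c{\mu_0\sqrt N}.$$
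There $\tau$ and $\mathbf c$ change the phase by a smooth bounded function. Hence $S(t)=\mathcal F_\ell(\omega,\chi_\omega)$ with a cutoff $\chi_\omega$.

By (5.8), the points $\omega_\sigma$ with $\sigma\ll\ell$ lie over lattices $\xi_{t,\mu e^{\nu\sigma}}g$ with $|g|_{T^{1/3}}\ll(\rho T^{2/3})^{-1}$. Thus (5.1) and Lemma 9 give
$$\mathcal S_{\ell,C'}(\omega)\lesssim T^{1/3}(1+\rho^{-3/2})Z(t),$$
where $Z=1$ in Case I and $Z=Z_G$ in Case II. By (5.9), our region has measure $\gtrsim(TN)^{-3/2}$ per unit of $t$. So (5.10) and separation yield
$$\int_{T/2}^{3T}|S(t)|^{12}Z(t)^{-5}dt\lesssim(TN)^{3/2}\rho^{12}T^2(1+\rho^{-9})\ll T^{3/2}N^{15/2}(1+G^9T^{-3}).$$
Summing over the pieces and multiplying by $T^3N^{-9}$ proves Theorem 3, since $\delta$ is arbitrary.

## References

[1] F. V. Atkinson, The mean value of the Riemann zeta-function, Acta Math. **81** (1949), 353–376.

[2] E. Bombieri and H. Iwaniec, On the order of $\zeta(\frac12+it)$, Ann. Scuola Norm. Sup. Pisa **13** (1986), 449–472.

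[3] J. Bourgain, Decoupling, exponential sums and the Riemann zeta function, J. Amer. Math. Soc. **30** (2017), 205–224.

[4] J. Bourgain, C. Demeter and L. Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, Ann. of Math. **184** (2016), 633–682.

[5] A. de Faveri and M. Pandey, The sixth moment of the Riemann zeta function, arXiv:2610.01035.

[6] N. D. Elkies and C. T. McMullen, Gaps in $\sqrt n$ mod 1 and ergodic theory, Duke Math. J. **123** (2004), 95–139.

[7] S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, A short proof of $\ell^2$ decoupling for the moment curve, Amer. J. Math. **143** (2021), 1983–1998.

[8] L. Guth, A. Iosevich, Y. Ou and H. Wang, On Falconer's distance set problem in the plane, Invent. Math. **219** (2020), 779–830.

[9] D. R. Heath-Brown, The twelfth power moment of the Riemann zeta-function, Quart. J. Math. Oxford **29** (1978), 443–462.

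[10] M. N. Huxley, Exponential sums and lattice points III, Proc. London Math. Soc. **87** (2003), 591–609.

[11] A. Ivić, The Riemann zeta-function, Wiley, New York, 1985.

[12] A. Ivić, On the Riemann zeta-function and the divisor problem II, Central European J. Math. **3** (2005), 203–214.

[13] A. Ivić, On the Riemann zeta-function and the divisor problem IV, Uniform Distribution Theory **1** (2006), 125–135.

[14] A. Ivić, On the mean square of the zeta-function and the divisor problem, arXiv:math/0603491.

[15] H. Iwaniec and C. J. Mozzochi, On the divisor and circle problems, J. Number Theory **29** (1988), 60–93.

[16] M. Jutila, Riemann's zeta-function and the divisor problem, Ark. Mat. **21** (1983), 75–96; II, ibid. **31** (1993), 61–70.

[17] J. Marklof, Pair correlation densities of inhomogeneous quadratic forms, Ann. of Math. **158** (2003), 419–471.

[18] O. Robert and P. Sargos, Three-dimensional exponential sums with monomials, J. reine angew. Math. **591** (2006), 1–20.

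[19] N. Watt, A note on the mean square of $|\zeta(\frac12+it)|$, J. London Math. Soc. **82** (2010), 279–294.
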